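\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}

\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Ad}{\mathbb{A}}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\Epi}{\operatorname{Epi}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Mat}{\operatorname{Mat}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\vol}{\operatorname{vol}}

\title{Distribution of 3-Class Ranks in Characteristic Three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the Cohen--Lenstra prediction for the second moment of the $3$-torsion in class groups of quadratic extensions of every global function field of characteristic $3$, with no condition on the size of the constant field. It follows that at least $43.75\%$ of these extensions have relative class number divisible by $3$, where the conjectured proportion is $43.98\ldots\%$.
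\end{abstract}

\section{Main results}

Let $F$ be a global function field of characteristic $3$ with full constant field $\FF_q$, and let $T$ be a finite, possibly empty, set of places of $F$. For a quadratic extension $K/F$, let $\Cl_T(K)$ be the divisor class group of $K$ modulo the classes of the places above $T$, and let $\Cl_T(K/F)$ be the cokernel of $\Cl_T(F)\to\Cl_T(K)$. This group is finite. For $F=\FF_q(t)$ and $T=\{\infty\}$, it is the ideal class group of $K$.

We fix a finite set of places $S_0\supseteq T$ and an \'etale quadratic $F_v$-algebra $K_v$ for each $v\in S_0$. Let $u$ be the number of $v\in T$ for which $K_v$ is split. Let $\mc{K}_n$ be the set of quadratic extensions $K/F$ with discriminant of degree $2n$ and with $K\otimes F_v\simeq K_v$ for all $v\in S_0$. We study the moments
$$ E_k(n)=\frac{1}{|\mc{K}_n|}\sum_{K\in\mc{K}_n}\big|\Epi\big(\Cl_T(K/F),(\ZZ/3)^k\big)\big|, $$
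for which the Cohen--Lenstra heuristic predicts the limit $3^{-ku}$. The first moment bounds the proportion of class numbers divisible by $3$ from above. The second moment is what is needed to bound it from below.

\begin{theorem}\label{main1}
Let $F$ be any global function field of characteristic $3$. Then
$$ \lim_{n\to\infty}E_1(n)=3^{-u}\qquad\text{and}\qquad\lim_{n\to\infty}E_2(n)=9^{-u}. $$
\end{theorem}

Let $h_K$ and $h_F$ denote the divisor class numbers of $K$ and $F$.

\begin{theorem}\label{main2}
Let $F$ be any global function field of characteristic $3$. Then
$$ \liminf_{n\to\infty}\frac{\big|\{K\in\mc{K}_n : 3\text{ divides }h_K/h_F\}\big|}{|\mc{K}_n|}\geq\frac{7}{16}. $$
\end{theorem}

Both theorems apply to $F=\FF_3(t)$. The prediction is due to Cohen and Lenstra \cite{CL}. Friedman and Washington \cite{FW} carried it over to function fields, Wood \cite{Wood} added local conditions, and the model of Cais, Ellenberg and Zureick-Brown \cite{CEZB} extends it to the $p$-part in characteristic $p$. The first limit in Theorem \ref{main1} is a theorem of Davenport--Heilbronn type, see \cite{DH,DW,BSW}, and we claim novelty only for the second. Higher moments over $\FF_q(t)$ were obtained by Achter \cite{Achter} and by Ellenberg, Venkatesh and Westerland \cite{EVW} in the limit $q\to\infty$, and by Landesman and Levy \cite{LL} for fixed $q$ that is large in terms of the target group. These works require the order of the target group to be prime to $q$. In characteristic $3$, we know of no published proof of the second limit or of a positive proportion in Theorem \ref{main2}. Explicit constructions as in \cite{CM} only produce sets of density zero. For bounds towards the analogous statements over $\mathbb{Q}$, see \cite{HB3,HBP}.

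The proof has five steps. A \textit{Cartier} formula describes the $3$-torsion of $F(\sqrt f)$ by differentials $\omega$ with $\mc{C}(f\omega)=\omega$. This equation is linear in $f$, so we fix the differentials and count the functions $f$. A \textit{Wronski} formula shows that pairs of differentials which admit many $f$ contribute little. An \textit{Euler} formula evaluates the expected main term. The main difficulty is that two differentials impose as many conditions as $f$ has coefficients, so that Riemann--Roch does not control the local behaviour of $f$. This control comes from a \textit{Poisson--Kloosterman} formula. An \textit{Eratosthenes} formula then restricts the count to squarefree $f$.

Three of the techniques have known sources. Decomposing $f$ into cubes in order to read the Cartier operator as a linear form is how Garton, Thunder and Weir \cite{GTW} treat the equation $\mc{C}(f\omega)=0$. The truncation of large primes follows the pattern of \cite{Poonen}. The differencing in Lemma \ref{cancel} is a version of the $q$-analogue of van der Corput's method, as used in \cite{HB1}.

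\section{Consequences on the divisibility of class numbers}

Let $r(K)$ be the $3$-rank of $\Cl_T(K/F)$ and $Y=3^{r(K)}$. The numbers of epimorphisms onto $\ZZ/3$ and $(\ZZ/3)^2$ are $e_1=Y-1$ and $e_2=(Y-1)(Y-3)$. We write $[\,\cdot\,]$ for the indicator of a condition and $\mathbf{P}_n$ for proportions in $\mc{K}_n$.

\begin{lemma}\label{ine}
We have $e_1/2-e_2/16\leq[r(K)\geq1]\leq e_1/2$ and $e_1/2-e_2/12\leq[r(K)=1]$.
\end{lemma}
\begin{proof}
The two lower bounds equal $(Y-1)(11-Y)/16$ and $(Y-1)(9-Y)/12$. At $Y=1,3,9$ they take the values $0,1,1$ and $0,1,0$, and both are negative for $Y\geq27$. The upper bound is clear.
\end{proof}

\begin{cor}\label{prop}
As $n\to\infty$, we have
$$ \frac{3^{-u}}{2}-\frac{9^{-u}}{16}-o(1)\leq\mathbf{P}_n(r\geq1)\leq\frac{3^{-u}}{2}+o(1)\qquad\text{and}\qquad\mathbf{P}_n(r=1)\geq\frac{3^{-u}}{2}-\frac{9^{-u}}{12}-o(1). $$
\end{cor}
\begin{proof}
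Average Lemma \ref{ine} over $\mc{K}_n$ and apply Theorem \ref{main1}.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{main2}.}]
Take $T=\emptyset$, so that $u=0$. The $3$-part of $|\Cl_T(K/F)|$ is then the $3$-part of $h_K/h_F$, and Corollary \ref{prop} applies.
\end{proof}

For $F=\FF_q(t)$ and $T=\{\infty\}$, the cases $u=0$ and $u=1$ are those of imaginary and real quadratic fields. The lower bounds compare with the predictions of \cite{CL} as follows.
$$
\begin{array}{c|cc|cc}
 & \multicolumn{2}{c|}{r\geq1} & \multicolumn{2}{c}{r=1}\\
 & \text{lower bound} & \text{predicted} & \text{lower bound} & \text{predicted}\\ \hline
\text{imaginary} & 7/16=0.4375 & 0.4398\ldots & 5/12=0.4166\ldots & 0.4200\ldots\\
\text{real} & 23/144=0.1597\ldots & 0.1598\ldots & 17/108=0.1574\ldots & 0.1575\ldots
\end{array}
$$
We do not prove the full Cohen--Lenstra law. A third differential overdetermines $f$, and our method gives no information on $E_k(n)$ for $k\geq3$.

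\section{Notations and preliminaries}

Let $X$ be the smooth projective curve of $F$, let $g$ be its genus, and let $\Omega$ be its canonical sheaf. For a place $v$, we have the completion $F_v$, its valuation ring $O_v$, a fixed uniformiser $\pi_v$, and the norm $\|v\|=q^{\deg v}$. Divisors are written additively, $\mf{a}_v$ is the multiplicity of $v$ in $\mf{a}$, and $\lfloor\mf{a}/3\rfloor$ is formed place by place. We put $L(\mf{a})=H^0(X,\mc{O}(\mf{a}))$ and $D(\mf{a})=H^0(X,\Omega(\mf{a}))$. Let $\Ad$ be the adele ring and $\Ad(\mf{a})=\prod_v\pi_v^{-\mf{a}_v}O_v$. Compact groups carry their Haar probability measure unless we say otherwise.

A line bundle of degree $d$ has at most $q^{d+1}$ nonzero sections. There are $O(q^d)$ effective divisors and $h_F$ divisor classes of degree $d$. The sum $\sum_v\|v\|^{-s}$ diverges for $s=1$ and converges for $s=2$. We use these facts and the Riemann--Roch theorem freely. Implied constants may depend on $F$.

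The Cartier operator $\mc{C}$ is an additive operator on differentials with $\mc{C}(a^3\omega)=a\,\mc{C}(\omega)$. For any separating element $t$, it satisfies $\mc{C}(dt)=\mc{C}(t\,dt)=0$ and $\mc{C}(t^2dt)=dt$. Further, $\res_v(\mc{C}\omega)^3=\res_v(\omega)$. On a function field with finite constant field, the fixed points of $\mc{C}$ are exactly the logarithmic differentials $dx/x$.\footnote{See Theorem 9.2.2 in \cite{GS}. The application to torsion in class groups goes back to Cartier and Serre \cite{Serre}.}

Let $R$ be $F$ or $F_v$ with a separating element $t$, or let $R=O_v$ with an element $t$ whose differential has order $0$. Then $1,t,t^2$ is a basis of $R$ over its subring of cubes. We write $x^{(3)}$ for the entrywise cube of a column $x$. A column $h\in R^k$ and an element $f\in R$ have unique expansions
$$ h=x_0^{(3)}+t\,x_1^{(3)}+t^2x_2^{(3)},\qquad f=t^2f_0^3+tf_1^3+f_2^3. $$
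We call $H=(x_0\,|\,x_1\,|\,x_2)\in\Mat_{k\times3}(R)$ the \emph{matrix} of $h$, or of the tuple of differentials $h\,dt$, and we put $\mathbf{f}=(f_0,f_1,f_2)^{\mathsf T}$. The maps $h\mapsto H$ and $f\mapsto\mathbf{f}$ are isomorphisms of additive groups. The rules for $\mc{C}$ give $\mc{C}(fh\,dt)=(H\mathbf{f})\,dt$, so that
\begin{equation}\label{linear}
\mc{C}(fh_i\,dt)=h_i\,dt\quad\text{for }i=1,\ldots,k\qquad\Longleftrightarrow\qquad H\mathbf{f}=h.
\end{equation}

Let $\varphi$ be the absolute Frobenius of $X$. For a line bundle $\mc{M}$ of degree $m$, the sheaf $\varphi_*\mc{M}$ is a vector bundle of rank $3$ and degree $m+2g-2$. It has the same sections as $\mc{M}$, and the expansion above gives local coordinates on it. For a line bundle $\mc{N}$, adjunction and duality\footnote{See Exercises III.6.10 and III.7.2 in \cite{Har}.} give isomorphisms of groups
\begin{equation}\label{adj}
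\Hom(\mc{N},\varphi_*\mc{M})\simeq H^0(\mc{M}\otimes\mc{N}^{-3}),\qquad\Hom(\varphi_*\mc{M},\mc{N})\simeq H^0(\mc{M}^{-1}\otimes\mc{N}^3\otimes\Omega^{-2}).
\end{equation}

\section{Cartier formula}

In this section, we express the $3$-rank by the Cartier operator. For a divisor $\mf{a}$ and $f\in L(2\mf{a})$, consider the $\FF_3$-vector space
$$ V(f,\mf{a})=\{\omega\in D(\mf{a}) : \mc{C}(f\omega)=\omega\}. $$
The \emph{normalisations} at $v$ with respect to $\mf{a}$ are $\tilde f_v=\pi_v^{2\mf{a}_v}f\in O_v$ and $\tilde\omega_v=\pi_v^{\mf{a}_v}\omega\in O_v\,d\pi_v$. The equation $\mc{C}(f\omega)=\omega$ is equivalent to $\mc{C}(\tilde f_v\tilde\omega_v)=\tilde\omega_v$. We also regard $T$ as a reduced divisor.

\begin{prop}\label{cartier}
Let $\mf{b}$ be a divisor of positive degree, and let $f\in L(2\mf{b})$ be such that $\dv f+2\mf{b}$ is reduced. Let $K=F(\sqrt f)$, and suppose that exactly $u$ places of $T$ split in $K$. Then
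$$ \dim V(f,\mf{b}+T)=r(K)+u. $$
\end{prop}
\begin{proof}
Let $\mathrm{Sel}$ be the group of classes in $K^\times/K^{\times3}$ whose valuations are divisible by $3$ at all places not above $T$. There is an exact sequence
$$ 1\to O_{K,T}^\times/O_{K,T}^{\times3}\to\mathrm{Sel}\to\Cl_T(K)[3]\to1. $$
We pass to the $(-1)$-eigenspaces of the involution of $K/F$. The first has dimension $u$ by the unit theorem, since all constants are cubes. The $(+1)$-eigenspace of $\Cl_T(K)\otimes\ZZ_3$ is the image of $\Cl_T(F)\otimes\ZZ_3$. Hence its $(-1)$-eigenspace is the $3$-part of $\Cl_T(K/F)$, and $\mathrm{Sel}^-$ has dimension $r(K)+u$.

The map $x\mapsto dx/x$ identifies $\mathrm{Sel}^-$ with the anti-invariant differentials on $K$ which are fixed by $\mc{C}$ and regular outside $T$. Their poles are at most simple. Every anti-invariant differential has the form $\omega/\sqrt f$ for a differential $\omega$ on $F$, and
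$$ \mc{C}\big(\omega/\sqrt f\big)=\mc{C}\big(f\omega/\sqrt f^{\,3}\big)=\mc{C}(f\omega)/\sqrt f. $$
Normalise with respect to $\mf{b}$, so that $\tilde f_v$ has valuation $0$ or $1$. At a place above $v$, the order of $\omega/\sqrt f$ is then the order of $\tilde\omega_v$ or twice that order, respectively. Thus $\mathrm{Sel}^-$ corresponds exactly to $V(f,\mf{b}+T)$.
\end{proof}

\begin{lemma}\label{shrink}
For a place $v$ and $f\in L(2\mf{a}-2v)$, we have $|V(f,\mf{a})|\leq3\,|V(f,\mf{a}-v)|$.
\end{lemma}
\begin{proof}
Normalise with respect to $\mf{a}-v$. For $\omega\in V(f,\mf{a})$, the differential $\tilde\omega_v$ has at most a simple pole. Its residue $a$ satisfies $a^3=\tilde f_v(v)\,a$, which has at most three solutions. The kernel of $\omega\mapsto a$ is $V(f,\mf{a}-v)$.
\end{proof}

\section{Wronski formula}

From now on, let $k\in\{1,2\}$. Let $\mc{M}$ be a line bundle of degree $m$, and let $\omega=(\omega_1,\ldots,\omega_k)$ be a tuple of global sections. We call $\omega$ \emph{nondegenerate} if the section $\omega_1\wedge\dots\wedge\omega_k$ of $\bigwedge^k\varphi_*\mc{M}$ is nonzero, and we then write $\mf{g}=\mf{g}(\omega)$ for its divisor of zeros. In this section, we show that tuples with large $\mf{g}$ are negligible.

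After trivialising $\mc{M}$ over $O_v$ and taking $t=\pi_v$, the tuple becomes a column $h$ with matrix $H$. Then $\mf{g}_v$ is the least valuation of a $k\times k$ minor of $H$. For $k=2$, put $\Delta_{ij}=\det(x_i\,|\,x_j)$. The local expressions $h_1\,dh_2-h_2\,dh_1$ define the Wronskian $W(\omega)\in H^0(\mc{M}^2\otimes\Omega)$.

\begin{lemma}\label{wronski}
Let $k=2$.
\begin{enumerate}
\item[(a)] A pair is nondegenerate if and only if $W(\omega)\neq0$. In that case, $\mf{g}=\lfloor\dv W(\omega)/3\rfloor$.
\item[(b)] Let $\mc{M}=\Omega(\mf{a})$ and $\omega_1,\omega_2\in V(f,\mf{a})$. The pair is nondegenerate if and only if it is linearly independent over $\FF_3$. In that case, the section $\omega_1\omega_2(\omega_1+\omega_2)(\omega_1-\omega_2)$ of $\mc{M}^4$ vanishes along $3\mf{g}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) follows from the local identity
$$ \det(h\,|\,dh/dt)=\Delta_{01}^3-t\,\Delta_{02}^3+t^2\Delta_{12}^3, $$
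whose three terms have valuations in different classes modulo $3$. For (b), apply (\ref{linear}) to the normalisations. It gives $h^{(3)}=\sum_if_i^3x_i^{(3)}$ with $f_i\in O_v$. Together with $h=\sum_jt^jx_j^{(3)}$, this yields
$$ h_1h_2(h_1+h_2)(h_1-h_2)=\det(h^{(3)}\,|\,h)=\sum_{i,j}f_i^3\,t^j\,\Delta_{ij}^3. $$
This proves the vanishing statement, and it shows that an independent pair is nondegenerate. The converse is clear.
\end{proof}

\begin{lemma}\label{count}
\begin{enumerate}
\item[(a)] For every real $w$, there are $O(q^{km-w})$ nondegenerate $k$-tuples with $\deg\mf{g}\geq w$, uniformly in $\mc{M}$. For $k=1$ and $w\geq0$, there are only $O(q^{m-2w})$.
\item[(b)] The matrices in $\Mat_{k\times3}(O_v)$ whose $k\times k$ minors are divisible by $\pi_v^a$ have volume at most $2\|v\|^{-2a}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) It suffices to count tuples with $\deg\mf{g}=w$ for an integer $w\geq0$. For $k=1$, there are $O(q^w)$ choices of $\mf{g}$ and $O(q^{m-3w})$ nonzero sections of $\mc{M}(-3\mf{g})$.

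For $k=2$, the saturation $\mc{W}$ of $\mc{O}\omega_1\oplus\mc{O}\omega_2$ in $\varphi_*\mc{M}$ contains $\mc{O}^2$ with colength $w$. So it has at most $q^{w+2}$ sections. The quotient $\mc{Q}=\varphi_*\mc{M}/\mc{W}$ is a line bundle of degree $m+2g-2-w$. By (\ref{adj}), there are $O(q^{2m-3w})$ such quotients. Each gives at most $q^{2w+4}$ pairs.

(b) The case $k=1$ is clear. For $k=2$, let $\pi_v^b$, with $b\leq a$ maximal, divide the first row. The second row must then lie in a subgroup of index $\|v\|^{2(a-b)}$. The volume is at most $\sum_{b\geq0}\|v\|^{-3b-2(a-b)}\leq2\|v\|^{-2a}$.
\end{proof}

We now take $\mc{M}=\Omega(\mf{a})$, so that $m=\deg\mf{a}+2g-2$, and we assume $m$ to be large. Put
$$ \kappa=|L(2\mf{a})|\,/\,|D(\mf{a})|^k. $$
Then $|L(2\mf{a})|\asymp q^{2m}$ and $\kappa\asymp q^{(2-k)m}$. Let $N(\omega)$ be the number of $f\in L(2\mf{a})$ with $\omega\in V(f,\mf{a})^k$.

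\begin{lemma}\label{surj}
Let $k=1$, let $\mf{d}$ be an effective divisor, and let $m$ be large in terms of $\deg\mf{d}$. For every nonzero $\omega\in D(\mf{a})$, the map $f\mapsto\mc{C}(f\omega)$ sends $L(2\mf{a}-3\mf{d})$ onto $D(\mf{a}-\mf{d}-\mf{g})$. This space has index $q^{\deg(\mf{d}+\mf{g})}$ in $D(\mf{a})$.
\end{lemma}
\begin{proof}
In local coordinates the map is $\mathbf{f}\mapsto H\mathbf{f}$. It therefore gives an exact sequence of bundles
$$ 0\to\mc{B}\to\varphi_*\mc{O}(2\mf{a}-3\mf{d})\to\Omega(\mf{a}-\mf{d}-\mf{g})\to0, $$
where $\mc{B}$ has rank $2$ and degree $\deg(\mf{a}-2\mf{d}+\mf{g})$. The middle term has vanishing $H^1$, hence so has the last term, and this gives the index. Suppose $H^1(\mc{B})\neq0$. Then there is a nonzero map $\mc{B}\to\Omega$, whose kernel is a line bundle of degree at least $\deg(\mf{a}-2\mf{d})-2g+2$. By (\ref{adj}), this degree is at most $\frac23\deg\mf{a}$, which is impossible for large $m$.
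\end{proof}

\begin{prop}\label{tail}
Every nondegenerate tuple satisfies $N(\omega)\ll\kappa\,q^{\deg\mf{g}}$. Further, there are numbers $\varepsilon(J)$ with $\varepsilon(J)\to0$ for $J\to\infty$ such that
$$ \sum_{\substack{\omega\textup{ nondegenerate}\\ \deg\mf{g}(\omega)>J}}N(\omega)\leq\big(\varepsilon(J)+o(1)\big)\,|L(2\mf{a})|\qquad\text{as }m\to\infty. $$
\end{prop}
\begin{proof}
For $k=1$, both claims follow from Lemma \ref{surj} with $\mf{d}=0$ and Lemma \ref{count}(a). Let $k=2$ and $w=\deg\mf{g}$. An element $f$ is determined by the map $\mc{C}(f\,\cdot\,):\varphi_*\mc{M}\to\mc{M}$. For two solutions $f$, these maps differ by an element of $\Hom(\mc{Q},\mc{M})$, with $\mc{Q}$ as in the proof of Lemma \ref{count}. Hence $N(\omega)\ll q^w$. It remains to bound $\sum q^w$ over the nondegenerate pairs with $N(\omega)>0$ and $w>J$. We distinguish three ranges.

\emph{First range: $3w\leq m-2g+1$.} For a fixed divisor $\mf{g}$ in this range, the sections of $\mc{M}$ are equidistributed modulo $3\mf{g}$. So the local matrices are equidistributed modulo $\mf{g}$. At a place with $\mf{g}_v\geq2$ we use Lemma \ref{count}(b). At a place with $\mf{g}_v=1$, the reduction of $H$ has rank at most one, and by (\ref{linear}) its column space contains $h\equiv x_0^{(3)}$. Either $x_0\equiv0$ and the other two columns are dependent, or all columns lie on one of the four lines defined over $\FF_3$. This leaves at most $6\|v\|^3$ of the $\|v\|^6$ matrices. The sum over the first range is thus $O(q^{2m})$ times a tail of the convergent series obtained by expanding
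$$ \prod_v\Big(1+6\|v\|^{-2}+2\sum_{a\geq2}\|v\|^{-a}\Big). $$

Outside the first range, we have $m/3-O(1)\leq w\leq2m/3+O(1)$ by Lemma \ref{wronski}(a). Let $\mf{e}$ be the divisor of common zeros of $\omega_1$ and $\omega_2$ as sections of $\mc{M}$, and let $e=\deg\mf{e}$.

\emph{Second range: $e>m/36$.} Let $\omega'$ be the same pair, regarded as sections of $\mc{M}(-\mf{e})$. Then $\dv W(\omega)=2\mf{e}+\dv W(\omega')$. Write $\mf{e}=\mf{e}'+\mf{e}''$, where $\mf{e}'$ is supported on the zeros of $W(\omega')$ and $\mf{e}''$ is prime to them, and let $e',e''$ be the degrees. At a zero $v$ of $W(\omega')$, we have $\mf{g}(\omega')_v\geq\mf{g}_v-\mf{e}_v$. Elsewhere we have $\mf{g}_v\leq\frac23\mf{e}_v$. Hence
$$ \deg\mf{g}(\omega')\geq w-e'-\tfrac23e''. $$
Fix $w,e',e''$. There are $O(1)$ choices for the isomorphism class of $\mc{M}(-\mf{e})$. By Lemma \ref{count}(a), there are then $O(q^{2(m-e)-w+e'+2e''/3})$ choices for $\omega'$. The section $W(\omega')$ has $\nu=O(m/\log m)$ distinct zeros. So the number of choices for $\mf{e}'$ is at most $q^{\delta m}(1-q^{-\delta})^{-\nu}$ for every $\delta>0$, that is $q^{o(m)}$. There are $O(q^{e''})$ choices for $\mf{e}''$. These data determine $\omega$ up to a constant factor. With the weight $q^w$, the contribution is at most
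$$ q^{2m-e'-e''/3+o(m)}\leq q^{2m-m/108+o(m)}. $$

\emph{Third range: $e\leq m/36$.} The four sections $\omega_1$, $\omega_2$, $\omega_1\pm\omega_2$ have divisors $\mf{e}+\mf{k}_i$, where the $\mf{k}_i$ have pairwise disjoint supports. Put $\mf{g}_i=\lfloor\mf{k}_i/3\rfloor$ and $w_i=\deg\mf{g}_i$, and label the sections $\theta_1,\ldots,\theta_4$ such that $w_1\geq\dots\geq w_4$. Lemma \ref{wronski}(b) gives $3\mf{g}\leq4\mf{e}+\sum\mf{k}_i$, whence $\mf{g}\leq2\mf{e}+\sum\mf{g}_i$. It follows that
$$ w_1+w_2+w_3\geq\tfrac34(w-2e). $$
Choose $\mf{g}_1,\mf{g}_2,\mf{g}_3$, and then the nonzero section $\theta_1$ of $\mc{M}(-3\mf{g}_1)$. Since $\theta_3=\pm\theta_1\pm\theta_2$, the section $\theta_2$ is now determined modulo $3\mf{g}_2+3\mf{g}_3$. For a given labelling and given degrees, the number of pairs is therefore
$$ \ll q^{w_1+w_2+w_3}\,q^{m-3w_1}\big(1+q^{m-3w_2-3w_3}\big)\leq q^m+q^{2m-\frac32(w-2e)}. $$
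With the weight $q^w$, this is $O(q^{5m/3}+q^{2m-m/12})$.

In the last two ranges there are only $m^{O(1)}$ choices of degrees, so they contribute $o(q^{2m})$.
\end{proof}

\section{Euler formula}

This section computes the local densities. Fix a place $v$ and a compact open set $U_v\subseteq O_v$, and take $t=\pi_v$. Let $h\in O_v^k$ have a matrix $H$ of rank $k$. The homomorphism $O_v\to O_v^k$, $f\mapsto H\mathbf{f}$, is open. Hence the image of the Haar measure restricted to $U_v$ has a locally constant density on $O_v^k$. Let $\rho_v(h\,dt)$ be the value of this density at the point $h$.

If $U_v=f^*+\pi_v^{3a}O_v$, then
\begin{equation}\label{rho}
\rho_v(h\,dt)=\vol(U_v)\cdot\big(O_v^k:\pi_v^aHO_v^3\big)\cdot\big[\,h-H\mathbf{f}^*\in\pi_v^aHO_v^3\,\big].
\end{equation}
Every $U_v$ is a finite disjoint union of such cosets, so $\rho_v$ is locally constant on the matrices of rank $k$. It equals $1$ if $U_v=O_v$ and $H$ has rank $k$ modulo $\pi_v$.

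\begin{lemma}\label{cv}
For $f\in O_v$, let $c_v(f)$ be the number of $\lambda\in F_v/O_v$ with $f\lambda^3=\lambda$. Then $c_v(f)=3$ if $f$ is a nonzero square lying in $\pi_vO_v$, and $c_v(f)=1$ otherwise.
\end{lemma}
\begin{proof}
If $\lambda$ has valuation $-j<0$, the equation says $f\lambda^2\equiv1\bmod\pi_v^j$. By Hensel's lemma, this holds exactly if $f=a^2$ for some $a$ of valuation $j$ and $\lambda\equiv\pm a^{-1}\bmod O_v$.
\end{proof}

\begin{prop}\label{euler}
We have
$$ \int_{O_v^k}\rho_v(h\,dt)\,dh=\int_{U_v}c_v(f)^k\,df. $$
\end{prop}
\begin{proof}
Let $\psi(x)=\exp\big(\frac{2\pi i}{3}\Tr\res_v(x\,dt)\big)$, with the trace taken down to $\FF_3$. Fourier inversion on $O_v^k$ gives
$$ \rho_v(h\,dt)=\sum_{\lambda\in(F_v/O_v)^k}\int_{U_v}\psi\big(\lambda\cdot(h-H\mathbf{f})\big)\,df. $$
Let $U_v$ be invariant under translation by $\pi_v^{3a}O_v$. The term of $\lambda$ vanishes unless $\lambda H\in\pi_v^{-a}O_v^3$. If $\lambda$ has exact denominator $\pi_v^j$ with $j\geq a$, this confines $H$ to a set of volume $\|v\|^{-3(j-a)}$. There are at most $\|v\|^{2j}$ such $\lambda$, so we may integrate over $h$ term by term.

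The trace of the residue is invariant under $\mc{C}$, and $\lambda_i\,\mc{C}(fh_i\,dt)=\mc{C}(\lambda_i^3fh_i\,dt)$. Hence the integrand equals $\prod_i\psi\big((\lambda_i-f\lambda_i^3)h_i\big)$. Its integral over $h$ is $1$ if $f\lambda_i^3=\lambda_i$ in $F_v/O_v$ for all $i$, and it is $0$ otherwise.
\end{proof}

For $U_v=O_v$, the integral is $1+O(\|v\|^{-2})$ by Lemma \ref{cv}. Thus, for $U=\prod_vU_v$ with $U_v=O_v$ for almost all $v$, we have a convergent Euler product
$$ \sigma_k(U)=\prod_v\int_{U_v}c_v(f)^k\,df. $$

\section{Poisson--Kloosterman formula}

We now show that $\sigma_k(U)$ is the true main term. Fix $U$ as above, a place $\mf{p}$ and a divisor $\mf{a}_0$, and let
$$ \mf{a}=\mf{a}_0+3M\mf{p},\qquad M\to\infty. $$
Let $N_U(\omega)$ be the number of $f\in L(2\mf{a})$ with $\omega\in V(f,\mf{a})^k$ and $\tilde f=(\tilde f_v)_v\in U$.

Fix a separating element $t\in F$. Let $S$ be a finite set of places which contains $\mf{p}$, the supports of $\mf{a}_0$ and $\dv(dt)$, the poles of $t$, and all $v$ with $U_v\neq O_v$. Let $O_S$ be the ring of $S$-integers and $F_S=\prod_{v\in S}F_v$. Let $\varpi\in F_S^\times$ have the component $\pi_{\mf{p}}$ at $\mf{p}$ and $1$ elsewhere.

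In this section, $H$ denotes the matrix of $\omega\in D(\mf{a})^k$ with respect to the global element $t$. It has entries in $O_S$. We call $\varpi^MH$ the \emph{position} of $\omega$. This is the matrix of $\varpi^{3M}\omega=(\pi_v^{-\mf{a}_{0,v}}\tilde\omega_v)_{v\in S}$. So it lies in a compact open subgroup
$$ Z\subseteq\Mat_{k\times3}(F_S),\qquad Z\simeq\prod_{v\in S}(O_v\,d\pi_v)^k, $$
which does not depend on $M$. Conversely, every matrix $H$ over $O_S$ with $\varpi^MH\in Z$ belongs to a tuple in $D(\mf{a})^k$. Let $Z^\circ\subseteq Z$ be the open set of full measure on which the determinant of the first $k$ columns is invertible in $F_S$. The product $\rho=\prod_{v\in S}\rho_v(\tilde\omega_v)$ is a locally constant function on $Z^\circ$. We call a nondegenerate tuple \emph{primitive} if $\mf{g}(\omega)$ is supported in $S$. For a primitive tuple, $H$ has rank $k$ modulo every $v\notin S$, and $\rho_v(\tilde\omega_v)=1$ for these $v$.

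A \emph{box} is a subset of $Z$ which is a coset of $\Mat_{k\times3}(\prod_{v\in S}\pi_v^{\mf{n}_v}O_v)$, for a divisor $\mf{n}$ supported in $S$. Let $M$ be large. The tuples with position in a given box are obtained by letting the entries of $H$ run independently through cosets of $L(M\mf{p}-\mf{n})$. Their proportion in $D(\mf{a})^k$ is the volume of the box, and their matrices are equidistributed modulo any fixed divisor prime to $S$.

For the next two lemmas, let $k=2$. Write $H=(B\,|\,c)$ with a $2\times2$ matrix $B$ and a column $c$, and suppose $\Delta=\det B\neq0$. The column with matrix $H$ is
\begin{equation}\label{hBc}
h(B,c)=h(B,0)+t^2c^{(3)}.
\end{equation}
Let $\psi_v(x)=\exp\big(\frac{2\pi i}{3}\Tr\res_v(x\,dt)\big)$. For $v\notin S$, this character has conductor $O_v$, and we put $A_v=O_v^2/BO_v^2$. The matrix $H$ has rank $2$ modulo $v$ if and only if $c$ generates $A_v$. In that case, the equation $zc=h(B,c)$ in $A_v$ determines $z\in O_v$ modulo $\Delta$. For $\eta\in O_S$, we define
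$$ \chi_{\eta,v}(B,c)=\begin{cases}\psi_v(\eta z/\Delta),&\text{if $c$ generates $A_v$},\\ 0,&\text{otherwise},\end{cases}\qquad\chi_\eta=\prod_{v\notin S}\chi_{\eta,v}. $$
The factors at places not dividing $\Delta$ are $1$, and $\chi_\eta$ vanishes on pairs that are not primitive.

\begin{lemma}\label{poisson}
Every compact open subset of $Z^\circ$ is a finite disjoint union of boxes with the following property. The function $\rho$ is constant on the box, and there are numbers $a_\eta$, almost all zero, such that
$$ N_U(\omega)=\kappa\rho+\sum_{0\neq\eta\in O_S}a_\eta\,\chi_\eta(H) $$
for all large $M$ and all primitive $\omega$ with position in the box.
\end{lemma}
\begin{proof}
The solutions of $H\mathbf{f}=h$ over $F$, $F_v$ or $\Ad$ are parametrised by $s=f_2/\Delta$. Let $I=I_S\times\prod_{v\notin S}I_v\subseteq\Ad$ be the set of $s$ whose solution satisfies $\tilde f\in U$. Then $N_U(\omega)=|F\cap I|$. For $v\notin S$, we have $I_v=z/\Delta+O_v$ with $z$ as above.

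The substitution $(H,\mathbf{f},h)\mapsto(\varpi^MH,\varpi^{2M}\mathbf{f},\varpi^{3M}h)$ preserves the equation and the parameter $s$. Hence the compact open set $I_S$ depends only on the position of $\omega$. The solution depends continuously on $s$ and on the position in $Z^\circ$, and $I_S$ is locally bounded. Since the sets $U_v$ are compact and open, $I_S$ is a locally constant function of the position. We choose boxes on which $I_S$ and $\rho$ are constant.

Let $\mu$ be the Haar measure on $\Ad$ with $\mu(\Ad/F)=1$, and let $\psi=\prod_v\psi_v$. Poisson summation gives
$$ |F\cap I|=\sum_{\eta\in F}\int_I\psi(\eta s)\,d\mu(s). $$
The term of $\eta$ vanishes unless $\eta\in O_S$. It is then $\chi_\eta(H)$ times the Fourier transform of the indicator of $I_S$ at $\eta$. This transform has compact support in $F_S$, so only finitely many $\eta$ occur.

It remains to compute $\mu(I)$. The isomorphism $\Ad^3\to\Ad$, $\mathbf{f}\mapsto f$, maps $F^3$ onto $F$ and hence $\mu^3$ to $\mu$. The linear map $\mathbf{f}\mapsto(H\mathbf{f},s)$ has determinant $1$. So $\mu(I)$ is the density at $h$, with respect to $\mu^2$, of the image of $\mu$ restricted to $\{f:\tilde f\in U\}$. The groups $\Ad(2\mf{a})$ and $\Ad(\mf{a}+\dv dt)$, in which $f$ and the $h_i$ lie, have the measures $|L(2\mf{a})|$ and $|D(\mf{a})|$. Passing to probability measures gives $\mu(I)=\kappa\prod_v\rho_v(\tilde\omega_v)=\kappa\rho$.
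\end{proof}

The class of $c^{(3)}$ in $A_v$ is not a function of the class of $c$, so the sum of $\chi_\eta$ over $c$ is not a complete exponential sum. We remove this term by shifting $c$ by vectors whose class vanishes in $A_v$ for all $v\notin S$ but one.

\begin{lemma}\label{cancel}
Fix a box in $Z^\circ$ and a nonzero $\eta\in O_S$. The average of $\chi_\eta(H)$ over the pairs with position in the box tends to $0$ as $M\to\infty$.
\end{lemma}
\begin{proof}
We drop $\eta$ from the notation. The column $c$ runs through a coset of $\Gamma=L(M\mf{p}-\mf{n})^2$, independently of $B$. There is a fixed divisor $\mf{n}'\geq-\mf{n}$ supported in $S$ such that the entries of $B$ lie in $L(M\mf{p}+\mf{n}')$. For a place $P\notin S$, put $Y_P=L(P-\mf{n}-\mf{n}')^2$. Fix $B$, and suppose that there are distinct places $P,Q\notin S$ such that
\begin{enumerate}
\item[(i)] $\Delta$ has valuation $1$ at $P$ and at $Q$,
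\item[(ii)] $t$ and $\eta$ are units at $Q$,
\item[(iii)] $(By)^{(3)}$ is nonzero in $A_Q$ for every nonzero $y\in Y_P$.
\end{enumerate}
Writing $\mathbf{E}_c$ for the average over $c$, we claim that
\begin{equation}\label{claim}
\big|\mathbf{E}_c\,\chi(B,c)\big|^2\leq C_1\|P\|^{-1}+2C_2(P)\,\|Q\|^{-1/2},
\end{equation}
where $C_1$ depends only on the box, and $C_2(P)$ only on the box and $P$.

Let $\Lambda$ be the group of those vectors $By$ with $y\in Y_P$ which are integral at $P$. Then $\Lambda\subseteq\Gamma$. Since $B$ has rank one modulo $P$, we have $|\Lambda|\geq|Y_P|/\|P\|\geq\|P\|/C_1$. Averaging over shifts by $\Lambda$ and applying the Cauchy--Schwarz inequality, we obtain
\begin{equation}\label{vdc}
\big|\mathbf{E}_c\,\chi(B,c)\big|^2\leq\frac{1}{|\Lambda|}\sum_{\lambda\in\Lambda}\Big|\mathbf{E}_c\,\chi(B,c+\lambda)\overline{\chi(B,c)}\Big|.
\end{equation}
The term $\lambda=0$ contributes at most $C_1/\|P\|$.

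Let $\lambda\neq0$, and put $\Phi_v(c)=\chi_v(B,c+\lambda)\overline{\chi_v(B,c)}$. The factor $\Phi_P$ depends only on $c$ modulo $P$. For $v\neq P$, the class of $\lambda$ in $A_v$ is zero. So $\Phi_v(c)$ vanishes unless $c$ generates $A_v$, and then (\ref{hBc}) gives
\begin{equation}\label{Phi}
\Phi_v(c)=\psi_v(\eta z'/\Delta),\qquad\text{where }z'c=t^2\lambda^{(3)}\text{ in }A_v.
\end{equation}
This depends only on the class of $c$ in $A_v$. Hence $\Phi=\prod_{v\notin S}\Phi_v$ is a product of functions on the factors of the finite group
$$ G=(O_P/\pi_PO_P)^2\times\prod_{v\notin S,\ v\neq P}A_v. $$

Next we bound the index of the image of $\Gamma$ in $G$. Choose an effective divisor $\mf{e}$ supported in $S$ with $\deg(\mf{e}-P)>2g-2$, so that $\Ad=F+\Ad(\mf{e}-P)$. Represent an element of $G$ by a vector $c\in\Ad^2$ which is integral outside $S$ and zero at $S$. Write $B^{-1}c=x+y$ with $x\in F^2$ and $y\in\Ad(\mf{e}-P)^2$. Then $Bx=c-By$ lies in $L(M\mf{p}+\mf{n}'+\mf{e})^2$ and represents the same element of $G$. Therefore the index is at most $C_2(P)=q^{2\deg(\mf{n}+\mf{n}'+\mf{e})}$.

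It follows that $|\mathbf{E}_c\,\Phi(c)|$ is bounded by a sum of at most $C_2(P)$ terms $|G|^{-1}|\sum_{c\in G}\Phi(c)\theta(c)|$, where $\theta$ is a character of $G$. Each term is a product of local averages of absolute value at most $1$. By (i), we may identify $A_Q$ with the residue field of $Q$. By (ii), (iii) and (\ref{Phi}), the average at $Q$ has the form
$$ \|Q\|^{-1}\sum_{c\neq0}\theta'(c^{-1})\,\theta_Q(c) $$
with a nontrivial additive character $\theta'$. The sum is $-1$ if $\theta_Q$ is trivial. Otherwise it is a Kloosterman sum, of absolute value at most $2\|Q\|^{1/2}$ by Weil's bound.\footnote{See Theorem 11.11 in \cite{IK}.} Inserting this into (\ref{vdc}) proves (\ref{claim}).

Finally, we find suitable $P$ and $Q$ for most $B$. For large $M$, the matrix $B$ is equidistributed modulo the squares of any fixed finite set of places outside $S$. The determinant has valuation $1$ at such a place $v$ with probability $(\|v\|^2-1)^2/\|v\|^5\geq\frac34\|v\|^{-1}$. Let $\delta>0$. As $\sum_v\|v\|^{-1}$ diverges, there is a finite set $\mc{P}$ of places $P\notin S$ with $C_1/\|P\|<\delta$ such that, for all but a proportion $\delta$ of the $B$, the determinant has valuation $1$ at some $P\in\mc{P}$.

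Let $Y$ be the finite set of nonzero vectors in $\bigcup_{P\in\mc{P}}Y_P$. For almost all $Q$, condition (ii) holds, all $y\in Y$ are integral and nonzero modulo $Q$, and $2C_2(P)\|Q\|^{-1/2}<\delta$ for all $P\in\mc{P}$. Given that $\Delta$ has valuation $1$ at $Q$, the kernel and the image of $B$ modulo $Q$ are uniformly distributed lines. Condition (iii) holds for all $P\in\mc{P}$ if the kernel contains no $y\in Y$ and the image is not defined over $\FF_3$. This fails with conditional probability at most $(|Y|+4)/(\|Q\|+1)$. Thus a large place $Q$ is suitable with probability at least $\frac12\|Q\|^{-1}$. By divergence again, a fixed finite set of places contains a suitable $Q$ for all but a proportion $\delta$ of the $B$.

By (\ref{claim}), the average of $\chi$ over the box has absolute value at most $2\delta+\sqrt{2\delta}$ for large $M$. Since $\delta$ was arbitrary, the lemma follows.
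\end{proof}

\begin{cor}\label{boxes}
Let $k\in\{1,2\}$, and let $Z'\subseteq Z^\circ$ be compact and open. The sum of $N_U(\omega)-\kappa\rho(\omega)$ over the primitive tuples with position in $Z'$ is $o(|L(2\mf{a})|)$.
\end{cor}
\begin{proof}
For $k=2$, combine Lemmas \ref{poisson} and \ref{cancel}. For $k=1$, we may assume by additivity that $U$ is a coset of $\prod_v\pi_v^{3\mf{d}_v}O_v$, with $\mf{d}$ effective and supported in $S$. Choose $f^*\in L(2\mf{a})$ with normalisation in $U$. By Lemma \ref{surj} and (\ref{rho}), both $N_U(\omega)$ and $\kappa\rho(\omega)$ equal $\kappa\,q^{\deg(\mf{g}-2\mf{d})}$ if $\omega-\mc{C}(f^*\omega)\in D(\mf{a}-\mf{d}-\mf{g})$, and both vanish otherwise.
\end{proof}

Let $i_k(f,\mf{a})$ be the number of linearly independent $k$-tuples in $V(f,\mf{a})$.

\begin{prop}\label{weighted}
For $k\in\{1,2\}$ and $\mf{a}=\mf{a}_0+3M\mf{p}$, we have
$$ \lim_{M\to\infty}\frac{1}{|L(2\mf{a})|}\sum_{f\in L(2\mf{a}),\ \tilde f\in U}i_k(f,\mf{a})=\sigma_k(U). $$
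\end{prop}
\begin{proof}
By Lemma \ref{wronski}(b), the sum equals $\sum N_U(\omega)$ over the nondegenerate tuples. Fix $J$, let $S$ contain all places of degree at most $J$, and let $Z'\subseteq Z^\circ$ be compact and open. A nondegenerate tuple not covered by Corollary \ref{boxes} either has $\deg\mf{g}>J$, or has $\deg\mf{g}\leq J$ and position outside $Z'$. By Proposition \ref{tail}, these tuples contribute at most
$$ \Big(\varepsilon(J)+O\big(q^J\vol(Z\setminus Z')\big)+o(1)\Big)\,|L(2\mf{a})|. $$

Consider the tuples with position in a given box in $Z^\circ$, and let $\delta_S=2\sum_{v\notin S}\|v\|^{-2}$. For fixed $J'$ and large $M$, Lemma \ref{count}(b) shows that $\mf{g}$ contains a place $v\notin S$ of degree at most $J'$ for a proportion at most $\delta_S$ of them. By Lemma \ref{count}(a), it contains a place of larger degree for a proportion $O(q^{-J'})$, with a constant depending on the box. So the proportion of primitive tuples in the box is at least $1-\delta_S-o(1)$.

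By Corollary \ref{boxes}, every limit point of our normalised sum therefore lies between
$$ (1-\delta_S)\int_{Z'}\rho\qquad\text{and}\qquad\int_{Z'}\rho+\varepsilon(J)+O\big(q^J\vol(Z\setminus Z')\big). $$
Let $Z'$ exhaust $Z^\circ$. By Proposition \ref{euler}, the integral tends to $\prod_{v\in S}\int_{U_v}c_v^k$. Now let $J\to\infty$.
\end{proof}

\section{Eratosthenes formula}

It remains to pass from all $f$ to those for which $\dv f+2\mf{a}-2T$ is reduced. Fix a place $\mf{p}$ and representatives $\mf{a}_0$ of the finitely many divisor classes of degree $0\leq d<3\deg\mf{p}$. Every class of nonnegative degree contains exactly one divisor $\mf{a}_0+3M\mf{p}$.

\begin{lemma}\label{sieve}
For a divisor $\mf{a}$ and a finite set of places $S$, we have
$$ \sum_{v\notin S}\ \sum_{0\neq f\in L(2\mf{a}-2v)}|V(f,\mf{a})|^2\ll q^{2\deg\mf{a}}\sum_{v\notin S}\|v\|^{-2}. $$
\end{lemma}
\begin{proof}
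The sum $\sum_{0\neq f\in L(2\mf{b})}|V(f,\mf{b})|^2$ depends only on the class of $\mf{b}$, and it is empty for $\deg\mf{b}<0$. Since $|V|^2=i_2+4i_1+1$, Proposition \ref{weighted} with $U=\prod_vO_v$ shows that this sum is $O(q^{2\deg\mf{b}})$ for all $\mf{b}$. Take $\mf{b}=\mf{a}-v$ and apply Lemma \ref{shrink}.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{main1}.}]
Let $U_v'$ be the set of $x\in O_v$ of valuation at most $1$, with the additional condition $F_v[y]/(y^2-x)\simeq K_v$ if $v\in S_0$. Put $U_v^*=\pi_v^2U_v'$ for $v\in T$, and $U_v^*=U_v'$ otherwise. These sets are compact, open and nonempty, and $U^*=\prod_vU_v^*$ has positive volume. By Lemma \ref{cv}, the function $c_v$ equals $3$ on $U_v^*$ for the $u$ split places of $T$, and it equals $1$ on all other $U_v^*$.

Write $K\in\mc{K}_n$ as $F(\sqrt f)$. Its discriminant is $\dv f+2\mf{b}$ for a unique divisor $\mf{b}$ of degree $n$, and the class of $\mf{b}$ depends only on $K$. After multiplying $f$ by a square, we may assume that $\mf{a}=\mf{b}+T$ is one of the chosen representatives. Then $f$ is unique up to $\FF_q^{\times2}$. Hence the pairs $(\mf{a},f)$ with $\deg\mf{a}=n+\deg T$, $f\in L(2\mf{a})$ and $\tilde f\in U^*$ cover each $K\in\mc{K}_n$ exactly $(q-1)/2$ times.

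For a finite nonempty set $S\supseteq S_0$, apply Proposition \ref{weighted} to $U^S=\prod_{v\in S}U_v^*\times\prod_{v\notin S}O_v$. As $S$ grows, $\sigma_k(U^S)$ tends to $3^{uk}\vol(U^*)$. An element $f$ with $\tilde f\in U^S\setminus U^*$ is a nonzero element of $L(2\mf{a}-2v)$ for some $v\notin S$. So Lemma \ref{sieve} yields
$$ \frac{1}{|L(2\mf{a})|}\sum_{f\in L(2\mf{a}),\ \tilde f\in U^*}i_k(f,\mf{a})\longrightarrow3^{uk}\vol(U^*) $$
for $k=1,2$, along each of the finitely many sequences $\mf{a}_0+3M\mf{p}$. The same holds for $k=0$ and $i_0=1$, with Riemann--Roch in place of Proposition \ref{weighted}.

By Proposition \ref{cartier}, we have $|V(f,\mf{a})|=3^uY$ with $Y=3^{r(K)}$. Thus the averages over $\mc{K}_n$ of $3^uY-1$ and of $(3^uY-1)(3^uY-3)$ tend to $3^u$ and $9^u$. It follows that the averages of $Y$ and $Y^2$ tend to $1+3^{-u}$ and $1+4\cdot3^{-u}+9^{-u}$. Since $E_1(n)$ and $E_2(n)$ are the averages of $Y-1$ and $Y^2-4Y+3$, their limits are $3^{-u}$ and $9^{-u}$.
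\end{proof}

\end{document}
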